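# Neither sticks nor clubs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a perfectly normal space of cardinality $\aleph_1$ which is not realcompact. It is an open subspace of a hereditarily normal Dowker space of cardinality $\aleph_1$, also constructed in ZFC. Spaces of these kinds are classical applications of $\clubsuit$ and its relatives. In place of guessing we use a hierarchy of small sets, applied in both coordinates of $\omega_1\times\omega_1$. If $2^{\aleph_0}=2^{\aleph_1}$, we also obtain a separable Dowker space of cardinality $\aleph_1$.

*Keywords: club principle, stick principle, perfectly normal space, realcompactness, Dowker space.*

*Mathematics Subject Classification: 03E05, 54D15, 54D60, 54G20.*

## 1. Laying down the sticks and clubs

The following two weakenings of $\diamondsuit$ are studied by Fuchino, Shelah and Soukup in [5].

> (stick): *Some family of $\aleph_1$ countably infinite subsets of $\omega_1$ has a member inside each uncountable subset of $\omega_1$.*
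>
> ($\clubsuit$): *There is such a family consisting of one cofinal $\omega$-sequence in each countable limit ordinal.*

They show that $\clubsuit$ can coexist with $\neg$CH and Martin's axiom for countable orders, while Martin's axiom for $\mathrm{Fn}(\omega_1,2)$ together with $\neg$CH refutes (stick). One then wants to know which applications of these principles really depend on them. We consider two of the oldest. All spaces below are Hausdorff.

A Tychonoff space is *realcompact* if every ultrafilter of zero sets with the countable intersection property is fixed. Ostaszewski [10] introduced $\clubsuit$ to build, under CH, a perfectly normal, countably compact, non-compact space of cardinality $\aleph_1$. Such a space is not realcompact. Weiss [16] showed that MA$+\neg$CH excludes countably compact examples. The question whether extra axioms are needed for a perfectly normal non-realcompact space of non-measurable size goes back to Blair (see [6]). Hernández-Hernández and Ishiu [6] obtained an example of size $\aleph_1$ consistent with $\mathrm{MA}_{\aleph_1}$.

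**Theorem 1.1.** (ZFC) *There is a perfectly normal, locally countable, zero-dimensional space of cardinality $\aleph_1$ which is not realcompact.*

A normal space is countably paracompact if and only if every increasing open cover $(G_n)_{n<\omega}$ can be shrunk to a cover by closed sets $F_n\subseteq G_n$. Equivalently, its product with $[0,1]$ is normal [4]. A normal space without this property is a *Dowker space*.

Dowker spaces of size $\aleph_1$ were obtained from $\clubsuit$ by de Caux [3], from CH by Juhász, Kunen and Rudin [7], and from (stick) by Rinot, Shalev and Todorčević [12]. The classical ZFC examples have size $\aleph_\omega^{\aleph_0}$ [13], $2^{\aleph_0}$ [1] and $\aleph_{\omega+1}$ [8], and Balogh's example [1] is hereditarily normal. Size $\aleph_2$ is reached in [17], where Rudin's problem [15] for size $\aleph_1$ is listed as open. We obtain size $\aleph_1$ together with hereditary normality.

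**Theorem 1.2.** (ZFC) *There is a hereditarily normal, locally countable, zero-dimensional Dowker space of cardinality $\aleph_1$. It has an open subspace as in Theorem 1.1.*

Countable regular spaces are Lindelöf, so both cardinalities are optimal. Both theorems hold in particular under the Proper Forcing Axiom.

**Corollary 1.3.** *If $2^{\aleph_0}=2^{\aleph_1}$, then there is a separable Dowker space of cardinality $\aleph_1$.*

Our points are pairs $\alpha<\beta$ of countable ordinals, and each has a rank in $\omega$. We arrange that a set which is positive for the Fubini square of the nonstationary ideal accumulates at almost every point of sufficiently large rank. This replaces guessing. The main work is to make the null sets $\sigma$-closed and to separate them without losing this accumulation.

Several ideas are borrowed. Ranks, and the absence of two disjoint large closed sets, are as in de Caux's space [3]. Gaining perfectness by making nonstationary sets $\sigma$-discrete is the idea of Pol's space [11]. The search for a ZFC example on tuples of countable ordinals was suggested by Davies's non-perfect space [2]. The one deep result we use is Moore's coloring [9].

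## 2. A coloring of pairs

**Fact 2.1.** (Moore [9, §5]) *There is $o:[\omega_1]^2\to2$ with the following property. Let $\mathcal A$ be an uncountable family of pairwise disjoint $k$-element subsets of $\omega_1$, let $B\subseteq\omega_1$ be uncountable, and let $\chi:k\to2$. Then there are $a\in\mathcal A$ and $\beta\in B$ with $\max a<\beta$ and $o(a(i),\beta)=\chi(i)$ for all $i<k$.*

Here $a(i)$ is the $i$-th element of $a$. The same holds with countably many colors. Indeed, give $\gamma<\beta$ the least $j$ with $o(\omega\gamma+j,\omega\beta)=1$, or $0$ if there is none. Each color is then guaranteed by finitely many values of $o$.

Fix such a coloring $e=(c,d)$ with values in $\omega\times[\omega]^{<\omega}$. A *pattern* is a finite partial function $\sigma$ from $\omega_1$ to the set of colors. Put
$$[\sigma]=\{\beta<\omega_1:\ \operatorname{dom}\sigma\subseteq\beta\text{ and }e(\gamma,\beta)=\sigma(\gamma)\text{ for all }\gamma\in\operatorname{dom}\sigma\}.$$
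The next lemma contains the usual properties of the associated L-space.

**Lemma 2.2.**

a) *For every stationary $S$ there is $\rho(S)<\omega_1$ such that $S\cap[\sigma]$ is stationary whenever $\operatorname{dom}\sigma\subseteq[\rho(S),\omega_1)$.*

b) *Every family $\Sigma$ of patterns has a countable subfamily $\Sigma_0$ such that $\bigcup_{\sigma\in\Sigma}[\sigma]\setminus\bigcup_{\sigma\in\Sigma_0}[\sigma]$ is countable.*

**Proof.** a): Otherwise, for each $\xi<\omega_1$ choose a nonempty $\sigma_\xi$ with domain in $[\xi,\omega_1)$ and a club $E_\xi$ missing $S\cap[\sigma_\xi]$. Uncountably many $\sigma_\xi$ have disjoint domains and the same sequence of values. So some $[\sigma_\xi]$ contains a point $\beta$ of $S\cap\triangle_\zeta E_\zeta$. Since $\xi<\beta$, we have $\beta\in E_\xi$, a contradiction.

b): Otherwise there are $\sigma_\xi\in\Sigma$ and increasing $\beta_\xi\in[\sigma_\xi]\setminus\bigcup_{\zeta<\xi}[\sigma_\zeta]$ for $\xi<\omega_1$. After thinning out, the domains form a $\Delta$-system and the patterns agree on the root. We may also assume that the remaining parts $a_\xi$ are nonempty, carry the same sequence of values, and satisfy $\beta_\zeta<\min a_\xi$ for $\zeta<\xi$. Apply the property of $e$ to the $a_\zeta$ with $\zeta$ even and the $\beta_\xi$ with $\xi$ odd. This gives $\beta_\xi\in[\sigma_\zeta]$, necessarily with $\zeta<\xi$, a contradiction. ∎

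## 3. Small sets

The notions of this section will be applied twice, once to each coordinate. A *frame* on a set $X$ consists of:

- a map $p:X\to\omega_1\setminus\{0\}$, called the *position*;
- a countable family $\mathcal T_\gamma$ of subsets of $X$ for each $\gamma<\omega_1$;
- *collars* $N(\xi,\nu)$ for $\xi<\nu<\omega_1$, with $p^{-1}\{\nu\}\subseteq N(\xi,\nu)\subseteq p^{-1}(\xi,\nu]$.

A *test on* $J\subseteq\omega_1$ is a finite intersection of members of $\bigcup_{\gamma\in J}\mathcal T_\gamma$. The set $X$ counts as a test. Write $Z[\nu]=Z\cap p^{-1}\{\nu\}$. A statement holds *eventually below* $\lambda>0$ if it holds on some interval $(\nu_0,\lambda)$ with $\nu_0<\lambda$. This is automatic for successor $\lambda$.

Let $\mathcal I$ be an ideal on $X$. We define *$k$-small at $\lambda$ mod $\mathcal I$* by recursion on $k$ and then on $\lambda$.

The set $Z$ is $0$-small at $\lambda$ if $Z[\nu]\in\mathcal I$ eventually below $\lambda$. It is $(k+1)$-small at $\lambda$ if, for each $\eta<\lambda$, eventually below $\lambda$ every $\nu$ satisfies one of:

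> (i) $Z\cap Q$ is $k$-small at $\nu$ for some test $Q$ on $[\eta,\lambda)$;
>
> (ii) $Z[\nu]\in\mathcal I$, and $Z$ is $(k+1)$-small at $\nu$.

*Small* means $k$-small for some $k$. In later statements, if no ideal is mentioned, the ideal is $\{\emptyset\}$.

**Lemma 3.1.**

a) *Suppose that $\nu_0<\lambda$, and that for all $\nu\in(\nu_0,\lambda)$ and all tests $Q$ on $\lambda$,*
$$(Z\cap Q)[\nu]\in\mathcal I\ \Longrightarrow\ (Z'\cap Q)[\nu]\in\mathcal I'.$$
*If $Z$ is $k$-small at $\lambda$ mod $\mathcal I$, then $Z'$ is $k$-small at $\lambda$ mod $\mathcal I'$.*

*The following hold mod any fixed ideal.*

b) *A $k$-small set is $(k+1)$-small.*

c) *The union of a $k$-small and an $l$-small set at $\lambda$ is $(k+l)$-small at $\lambda$.*

d) *For $\eta<\lambda$, the set of $\nu\in(\eta,\lambda)$ satisfying* (i) *is open in the order topology.*

**Proof.** a): Induct on $k$ and then on $\lambda$. The hypothesis passes from $Z,Z',\lambda$ to $Z\cap Q,Z'\cap Q,\nu$. Hence each of (i) and (ii) passes from $Z$ to $Z'$.

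b): A $0$-small set at $\lambda$ is $0$-small eventually below $\lambda$, which gives (i). The other cases follow by the same double induction.

c): Induct on $k+l$ and then on $\lambda$. If $k=0$ or $l=0$, use a). Otherwise consider $\nu$ close to $\lambda$. If both sets satisfy (ii) at $\nu$, so does their union. If at least one satisfies (i), intersect the tests involved. The sum of the indices at $\nu$ is then at most $k+l-1$, so the union satisfies (i).

d): Let $Q$ witness (i) at $\nu$. By the definition and b), eventually below $\nu$ every $\mu$ has a test $Q'$ on $[\eta,\nu)$ such that $Z\cap Q\cap Q'$ is $k$-small at $\mu$. ∎

By a), smallness at $\lambda$ passes to subsets and depends only on positions eventually below $\lambda$. We use this without further comment.

Call $U\subseteq X$ *screened* on $(\varepsilon,\varepsilon']$ if, whenever $\varepsilon\le\xi<\nu\le\varepsilon'$, some test $Q$ on $[\xi,\nu]$ satisfies $N(\xi,\nu)\cap U\cap Q=\emptyset$. The next two lemmas thicken a set by collars while preserving its smallness.

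**Lemma 3.2.** *Let $I=(\varepsilon,\varepsilon']$ be a countable interval, $H\subseteq X$, and $\mathcal I$ an ideal. Let $\mathcal C$ be a countable family of sets screened on $I$, closed under intersection with tests on $\varepsilon'$. For $\nu\in I$ there are $\xi_\nu\in[\varepsilon,\nu)$ and sets $V_\nu$, each obtained from $N(\xi_\nu,\nu)$ by removing finitely many members of $\mathcal C$, with the following properties. Here $W_\lambda=\bigcup\{V_\nu:\nu\in I\cap\lambda\}$.*

a) *$H[\nu]\setminus V_\nu\in\mathcal I$ for all $\nu\in I$.*

b) *Each $\lambda\in I$ lies in only finitely many intervals $(\xi_\nu,\nu]$.*

c) *If $U\in\mathcal C$, $\lambda\in I$, and $H\cap U$ is $k$-small at $\lambda$ mod $\mathcal I$, then $W_\lambda\cap U$ is $k$-small at $\lambda$.*

**Proof.** For $U\in\mathcal C$, $k<\omega$ and $\eta<\lambda\le\varepsilon'$, let $G(U,k,\eta,\lambda)$ be the open set of Lemma 3.1 d) for $Z=H\cap U$, mod $\mathcal I$. List these sets, together with the intervals $(\eta,\omega_1)$ for $\eta\le\varepsilon'$, as $G_0,G_1,\dots$. List $\mathcal C$ as $U_0,U_1,\dots$, and enumerate $I$ without repetition.

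If $\nu$ is the $j$-th element of $I$, choose $\xi_\nu\in[\varepsilon,\nu)$ so that $(\xi_\nu,\nu]\subseteq G_i$ whenever $i\le j$ and $\nu\in G_i$. Put
$$V_\nu=N(\xi_\nu,\nu)\setminus\bigcup\{U_i:\ i\le j,\ (H\cap U_i)[\nu]\in\mathcal I\}.$$
Then a) is clear. For b), note that $\xi_\nu\ge\lambda$ for all but finitely many $\nu>\lambda$.

We prove c) by induction on $k$ and then on $\lambda$, for all $U$ at once. We may assume that $\lambda$ is a limit. If $k=0$, then $V_\nu\cap U=\emptyset$ eventually below $\lambda$. So the positions in $W_\lambda\cap U$ are bounded below $\lambda$.

Suppose that $H\cap U$ is $(k+1)$-small at $\lambda$ mod $\mathcal I$. Fix $\eta<\lambda$, without loss of generality with $\eta\ge\varepsilon$, and let $G=G(U,k,\eta,\lambda)$. Choose $\nu_0\in[\eta,\lambda)$ such that every $\mu\in(\nu_0,\lambda)$ satisfies:

1. (i) or (ii) holds at $\mu$ for $H\cap U$, mod $\mathcal I$;
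2. $\xi_\mu\ge\eta$;
3. if $(H\cap U)[\mu]\in\mathcal I$, then $V_\mu\cap U=\emptyset$;
4. if $\mu\in G$, then $(\xi_\mu,\mu]\subseteq G$.

Fix $\nu\in(\nu_0,\lambda)$ and let $F=\{\mu\in[\nu,\lambda):\xi_\mu<\nu\}$. This set is finite by b). At positions $\le\nu$, the set $W_\lambda$ is contained in $W_\nu\cup\bigcup_{\mu\in F}V_\mu$.

Suppose first that $\nu\in G$, witnessed by $Q$. By induction, $W_\nu\cap U\cap Q$ is $k$-small at $\nu$. By screening and 2, some test $Q'$ on $[\eta,\lambda)$ misses $V_\mu\cap U$ for all $\mu\in F$. Then $Q\cap Q'$ witnesses (i) at $\nu$ for $W_\lambda\cap U$.

Suppose now that $\nu\notin G$. By 4, no $\mu\in F$ belongs to $G$. So (ii) holds at each $\mu\in F$, and $V_\mu\cap U=\emptyset$ by 3. Thus $W_\lambda\cap U$ agrees with $W_\nu\cap U$ at positions $\le\nu$. It is therefore empty at position $\nu$, and it is $(k+1)$-small at $\nu$ by induction. This is (ii). ∎

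Let $E$ be a club containing $0$. Its *blocks* are the intervals $(\varepsilon,\varepsilon']$ between consecutive elements of $E$. They partition $\omega_1\setminus(E'\cup\{0\})$, where $E'$ is the set of limit points of $E$.

**Lemma 3.3.** *Apply Lemma 3.2 to $H$ and $\mathcal I$ in each block $I$ of $E$, with a family $\mathcal C_I$, and let $W$ be the union of all the sets $V_\nu$. Let $\eta_0<\omega_1$, and let $\mathcal U$ be a family of sets closed under intersection with tests. Assume:*

> $(*)$ *For each $U\in\mathcal U$ and each block $I=(\varepsilon,\varepsilon']$ with $\varepsilon\ge\eta_0$, there are $U'\in\mathcal C_I$ and a test $T$ on $\{\varepsilon'\}$ with $U\cap T\cap p^{-1}(\varepsilon,\varepsilon')\subseteq U'$. Moreover, for every $k$ and $\nu\in I$, if $H\cap U$ is $k$-small at $\nu$ mod $\mathcal I$, then so is $H\cap U'$.*

*If $U\in\mathcal U$, $\eta_0<\lambda\in E'$, and $H\cap U$ is $k$-small at $\lambda$ mod $\mathcal I$, then $W\cap U$ is $(k+1)$-small at $\lambda$.*

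**Proof.** Induct on $\lambda$, for all $k$ and $U$. Fix $\eta<\lambda$. We may assume $\eta_0\le\eta\in E$. For $\nu>\eta$ close enough to $\lambda$, one of the following holds mod $\mathcal I$:

1. $H\cap U$ is $k$-small at $\nu$;
2. $k>0$, and $H\cap U\cap Q$ is $(k-1)$-small at $\nu$ for a test $Q$ on $[\eta,\lambda)$.

If $\nu\in E'$, then $W[\nu]=\emptyset$. The induction hypothesis gives (ii) for $W\cap U$ in the first case, and (i) in the second.

Otherwise $\nu$ lies in a block $I=(\varepsilon,\varepsilon']$ with $\eta\le\varepsilon<\varepsilon'<\lambda$. In both cases there is a test $Q$ on $[\eta,\lambda)$ such that $H\cap U\cap Q$ is $k$-small at $\nu$ mod $\mathcal I$. Take $U'$ and $T$ for $U\cap Q$ from $(*)$. By Lemma 3.2 c) for the block $I$, the set $W_\nu\cap U'$ is $k$-small at $\nu$.

Only finitely many $\mu\in I$ satisfy $\xi_\mu<\nu\le\mu$. Some test $Q'$ on $[\varepsilon,\varepsilon']$ misses $V_\mu\cap U'$ for all of them. At positions in $(\varepsilon,\nu)$ we have
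$$W\cap U\cap Q\cap T\cap Q'\subseteq W_\nu\cap U'.$$
So (i) holds at $\nu$. ∎

**Lemma 3.4.** *For each block $I=(\varepsilon,\varepsilon']$ of $E$ choose $\mu_I\in I$, and let $P$ be the union of the collars $N(\varepsilon,\mu_I)$. If $U$ is screened on every block with $\varepsilon\ge\eta_0$, then $P\cap U$ is $1$-small at every $\lambda\in E'$ above $\eta_0$.*

**Proof.** Induct on $\lambda$ and fix $\eta<\lambda$. If $\nu$ is close to $\lambda$ and lies in a block, a test on $[\eta,\lambda)$ removes all of $P\cap U$ from that block. This gives (i). If $\nu\in E'$, then (ii) holds by induction. ∎

## 4. The space

Let $X=\{(\alpha,\beta):0<\alpha<\beta<\omega_1\}$. *Column* $\alpha$ and *row* $\beta$ consist of the points with that first, respectively second, coordinate. For $Z\subseteq X$, write $Z{\restriction}\alpha$ for its part in column $\alpha$, and put $Z(\alpha)=\{\beta:(\alpha,\beta)\in Z\}$.

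Call $Z$ *thin* if every $Z(\alpha)$ is nonstationary. By normality of the club filter, this means that $Z$ meets only nonstationarily many rows. Call $Z$ *null* if $Z(\alpha)$ is nonstationary for club many $\alpha$, and *positive* otherwise. The thin sets and the null sets form $\sigma$-ideals.

Fix $r:\omega_1\to\omega$ with all fibers stationary. The *rank* of $(\alpha,\beta)$ is $r(\alpha)$. Let $L_n$ and $L_{\le n}$ be the sets of points of rank $n$ and of rank at most $n$. Each $L_n$ is positive.

For $\gamma<\omega_1$ and $i,n<\omega$, define the following sets of points $(\alpha,\beta)\in X$:
$$\begin{aligned}
A_\gamma&=\{\alpha\le\gamma\},\qquad B_\gamma=\{\beta\le\gamma\},\\
C_{\gamma,i}&=\{\alpha\le\gamma<\beta,\ c(\gamma,\beta)=i\},\\
R_{\gamma,n}&=\{\alpha<\gamma<\beta,\ r(\alpha)\le n,\ n+1\in d(\gamma,\beta)\},\\
O_\gamma&=\{\alpha=\gamma\}\cup\{\alpha<\gamma<\beta,\ r(\alpha)\le r(\gamma),\ 0\notin d(\gamma,\beta)\}.
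\end{aligned}$$
We call $\gamma$ the *parameter* of these sets. Let $\mathcal B_\delta$ be the Boolean algebra generated by those with parameter below $\delta$. It is countable for $\delta<\omega_1$. Let $\mathcal B=\mathcal B_{\omega_1}$, and let $\tau_0$ be the Hausdorff topology with base $\mathcal B$. Since $O_\gamma\subseteq L_{\le r(\gamma)}$, each $L_{\le n}$ is $\tau_0$-open.

**Lemma 4.1.**

a) *Each member of $\mathcal B$ agrees on $B_\beta$ with a member of $\mathcal B_\beta$.*

b) *If $(\alpha,\beta)\in U\in\mathcal B_\beta$, then there is a pattern $\sigma$ with $\beta\in[\sigma]$ and $\{\alpha\}\times[\sigma]\subseteq U$.*

c) *If $x=(\delta,\beta)\in U\in\mathcal B$, then there are $\delta_0<\delta$ and a pattern $\sigma$ with domain in $[\delta,\beta)$ such that $(\alpha,\beta')\in U$ whenever $\delta_0<\alpha<\delta$, $r(\alpha)\le r(\delta)$ and $\beta\ge\beta'\in[\sigma]$.*

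**Proof.** a): A generator with parameter $\ge\beta$ either contains $B_\beta$ or misses it.

b): Restrict $e(\cdot,\beta)$ to $\alpha$ and the parameters occurring in $U$.

c): Write $U$ as a Boolean combination of finitely many generators, including $O_\delta$. Let $\delta_0<\delta$ bound their parameters below $\delta$. For each parameter $\gamma\in[\delta,\beta)$ put $\sigma(\gamma)=(c(\gamma,\beta),D)$, where the finite set $D$ satisfies:

- $0\notin D$ if and only if $x\in O_\gamma$;
- $n+1\in D$ if and only if $x\in R_{\gamma,n}$, for the finitely many $n$ involved.

Let $(\alpha,\beta')$ be as in the statement. Since $r(\alpha)\le r(\delta)$, it meets every rank requirement that $x$ meets. So it lies in exactly the same of these generators as $x$. ∎

We use two frames on $X$.

The **row frame** has $p(\alpha,\beta)=\beta$, and
$$\mathcal T_\gamma=\{X\setminus C_{\gamma,i}:i<\omega\},\qquad N(\xi,\nu)=(B_\nu\setminus B_\xi)\cap\big(C_{\xi,c(\xi,\nu)}\cup(X\setminus A_\xi)\big).$$
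Every subset of $A_\varepsilon$ is screened on $(\varepsilon,\varepsilon']$.

The **column frame** has $p(\alpha,\beta)=\alpha$ and $N(\xi,\nu)=O_\nu\setminus A_\xi$. Here $\mathcal T_\gamma$ consists of $X\setminus O_\gamma$ and the sets
$$T_{\gamma,n}=R_{\gamma,n}\cup\{(\alpha,\beta):\alpha\ge\gamma\text{ or }r(\alpha)>n\}\qquad(n<\omega).$$
In this frame every set is screened on every interval.

In both frames the collars belong to $\mathcal B$ and the tests are $\tau_0$-closed. Column tests have three further properties.

> (C1) A column test on $\delta$ agrees, on each single column, with a member of $\mathcal B_\delta$.
>
> (C2) The members of $\mathcal T_\gamma$ contain all columns above $\gamma$.
>
> (C3) For a column test $Q$ on $[\delta,\omega_1)$, there is a pattern $\sigma$ with domain in $[\delta,\omega_1)$ such that $\{\alpha\}\times[\sigma]\subseteq Q$ whenever $0<\alpha<\delta$.

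For (C3), put $\delta$ and the parameters of $Q$ in the domain of $\sigma$, and let the $d$-values contain $0$ and each relevant $n+1$.

We speak of *row-small* and *column-small* sets. Let $\mathcal I_\beta$ be the ideal of sets which miss row $\beta$ and are row-small at $\beta$. A set $Z$ is *negligible at* $(\delta,\beta)$ if
$$Z{\restriction}\delta\in\mathcal I_\beta\quad\text{and}\quad Z\text{ is column-small at }\delta\text{ mod }\mathcal I_\beta.$$
By Lemma 3.1, the sets negligible at $x$ form an ideal. None of them contains $x$.

**The topology.** Declare $G\subseteq X$ *open* if for every $x\in G$ there are $U\in\mathcal B$ containing $x$ and a $\tau_0$-open set $Z$, negligible at $x$, with $U\setminus Z\subseteq G$.

This is a topology refining $\tau_0$, and all topological terms now refer to it. If $x\notin\overline H$, then $H\cap U$ is negligible at $x$ for some $U\in\mathcal B$ containing $x$. We do not claim that each set $U\setminus Z$ is itself a neighborhood of $x$.

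We shall repeatedly use the following observation.

> $(\dagger)$ If every open subset of a space is a countable union of clopen sets, then disjoint closed sets can be separated by a clopen set.

To see this, cover the space by countably many clopen sets, each missing one of the two closed sets, and make them disjoint.

**Lemma 4.2.** *$X$ is locally countable and has a base of clopen sets.*

**Proof.** The sets $B_\beta$ are countable and open. We show that $x=(\delta,\beta)$ has a clopen base, by induction on the coordinatewise order.

Let $H$ be closed with $x\notin H$. Choose $U\in\mathcal B$ with $x\in U\subseteq A_\delta\cap B_\beta$, and a $\tau_0$-open $Z\supseteq H\cap U$ negligible at $x$. The induction hypothesis and $(\dagger)$ apply to the countable open set $Y=(A_\delta\cap B_\beta)\setminus\{x\}$. So there is a relatively clopen $P\subseteq Y$ with $H\cap U\subseteq P\subseteq Z$.

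The complement of $P$ satisfies the condition for openness at $x$, because $P\subseteq Z$. It clearly satisfies it at its other points. Hence $U\setminus P$ is a clopen neighborhood of $x$ missing $H$. ∎

**Lemma 4.3.**

a) *If $S\subseteq(\alpha,\omega_1)$ is stationary, then for club many $\beta$ the set $\{\alpha\}\times S$ is not row-small at $\beta$.*

b) *If $Z$ is positive, then for club many $\delta$ it is not column-small at $\delta$ mod the thin sets.*

**Proof.** a): By induction on $k$, we find a club $E_k(S)$ at whose points $\{\alpha\}\times S$ is not $k$-small. For $k=0$, take the limit points of $S$.

For the successor step let $\eta=\max(\alpha,\rho(S))$. If $Q$ is a row test on $[\eta,\omega_1)$, then $S\cap Q(\alpha)$ is stationary by Lemma 2.2 a). Let $D$ be the club of those $\nu$ which lie in $E_k(S\cap Q(\alpha))$ for every row test $Q$ on $[\eta,\nu)$. Let $E_{k+1}(S)$ consist of the limit points of $S\cap D$ above $\eta$.

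At a point $\nu\in S\cap D$, alternative (ii) fails since $\nu\in S$. Alternative (i) fails too. Indeed, factors of a test with parameter $\ge\nu$ contain $B_\nu$ and can be dropped, and then $\nu\in D$ applies. So $E_{k+1}(S)$ is as required.

b): Let $S=\{\alpha:Z(\alpha)\text{ is stationary}\}$. Let $D$ be the club of $\delta$ with $\rho(Z(\alpha))\le\delta$ for all $\alpha\in S\cap\delta$. Define stationary sets by $S_0=S\cap D$ and $S_{k+1}=S_0\cap S_k'$, where the prime denotes limit points.

We show that if $\delta\in S_k'$ and $Q$ is a column test on $[\delta,\omega_1)$, then $Z\cap Q$ is not $k$-small at $\delta$ mod the thin sets. By (C3), $(Z\cap Q)(\alpha)$ is stationary for every $\alpha\in S\cap\delta$. This settles $k=0$.

For the successor step take $\alpha\in S_{k+1}$ close to $\delta$. The same observation excludes (ii) at $\alpha$. In (i), the factors with parameter below $\alpha$ can be dropped by (C2). What remains contradicts the induction hypothesis at $\alpha$.

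The club $\bigcap_kS_k'$ is as required. ∎

For $H\subseteq X$, a diagonal intersection now gives a club $E_H$ of limit ordinals $\lambda$ with the following property:

> Suppose that $\alpha<\lambda$, $U\in\mathcal B_\lambda$, $\operatorname{dom}\sigma\subseteq\lambda$, and $S=(H\cap U)(\alpha)\cap[\sigma]$ is stationary. Then $\rho(S)<\lambda$, and $\{\alpha\}\times S$ is not row-small at $\lambda$.

**Lemma 4.4.** *Let $\delta<\beta$ belong to $E_H$. If $(\delta,\beta)\notin\overline H$, then $H\cap L_{\le r(\delta)}$ is column-small at $\delta$ mod the thin sets.*

**Proof.** Choose $U\in\mathcal B$ containing $(\delta,\beta)$ with $H\cap U$ negligible there. Take $\delta_0$ and $\sigma$ from Lemma 4.1 c). Let $\delta_0<\alpha<\delta$, let $Q$ be a column test on $\delta$, and suppose that $(H\cap L_{\le r(\delta)}\cap Q){\restriction}\alpha$ is not thin.

Then $r(\alpha)\le r(\delta)$, and $S=(H\cap Q)(\alpha)$ is stationary. By (C1) and $\delta\in E_H$, we have $\rho(S)<\delta$. So $S\cap[\sigma]$ is stationary. Since $\beta\in E_H$, the set $\{\alpha\}\times(S\cap[\sigma]\cap\beta)$ is not row-small at $\beta$. It is contained in $H\cap U\cap Q$, so $(H\cap U\cap Q){\restriction}\alpha\notin\mathcal I_\beta$.

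The conclusion follows from Lemma 3.1 a). ∎

Lemmas 4.3 b) and 4.4 give the property which replaces $\clubsuit$.

**Corollary 4.5.** *If $H\cap L_{\le n}$ is positive, then $\overline H$ contains all points of rank at least $n$, apart from a null set.* ∎

## 5. Separation of null sets

Call a clopen set *tame* if each of its open subsets is a countable union of clopen sets. Countable clopen sets are tame by Lemma 4.2. Clopen subsets of tame sets are tame, and so is every clopen set which is a disjoint union of tame sets. An open set covered by countably many tame sets is a countable union of clopen sets, and $(\dagger)$ applies to it.

**Lemma 5.1.** *Every thin set is covered by countably many tame sets.*

**Proof.** Let $E$ be a club containing $0$ whose rows miss the given set. Form $P$ as in Lemma 3.4, in the row frame. It is $\tau_0$-open, and its part in each block is countable and clopen.

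If $\beta\in E'$, then $P{\restriction}\alpha\in\mathcal I_\beta$ for every $\alpha<\beta$, by Lemma 3.4. So $P$ is negligible at every point of row $\beta$. Hence $P$ is clopen, and therefore tame. Since each block is countable, countably many such sets $P$ cover all rows outside $E'$. ∎

**Lemma 5.2.** *Let $Y$ be open, and let $H\subseteq Y$ be thin and relatively closed. Then $H$ is contained in a thin, relatively clopen subset of $Y$.*

**Proof.** Work in the row frame with $\mathcal I=\{\emptyset\}$. Choose a club $E\ni0$ whose rows miss $H$. For a block $I=(\varepsilon,\varepsilon']$ let
$$\mathcal C_I=\{(U{\restriction}\alpha)\cap p^{-1}I:\ U\in\mathcal B,\ \alpha\le\varepsilon\}.$$
This family is countable by Lemma 4.1 a). Its members are $\tau_0$-closed and screened on $I$. So the set $W$ of Lemma 3.3 is $\tau_0$-open, contains $H$, and misses the rows in $E'$.

For each $\alpha$, condition $(*)$ holds for $\mathcal U=\{U{\restriction}\alpha:U\in\mathcal B\}$ and $\eta_0=\alpha$, by intersecting with $p^{-1}I$ and taking $T=X$.

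Let $x=(\delta,\beta)\in Y$ with $\beta\in E'$. Since $x\notin\overline H$, there is $U\in\mathcal B$ containing $x$ with $H\cap U$ negligible at $x$. By Lemma 3.3 and (C1), for all $\alpha\le\delta$ and all column tests $Q$,
$$(H\cap U\cap Q){\restriction}\alpha\in\mathcal I_\beta\ \Longrightarrow\ (W\cap U\cap Q){\restriction}\alpha\in\mathcal I_\beta.$$
By Lemma 3.1 a), $W\cap U$ is negligible at $x$.

In each countable open set $Y\cap p^{-1}I$, choose a relatively clopen $P_I$ with $H\cap p^{-1}I\subseteq P_I\subseteq W$. Then $P=\bigcup_IP_I$ is open and thin. The preceding paragraph shows that $Y\setminus P$ is open as well. ∎

**Lemma 5.3.** *Every $A_\delta$ is tame.*

**Proof.** Induct on $\delta$, starting from $A_0=\emptyset$. Write $A_{<\delta}=\bigcup_{\gamma<\delta}A_\gamma$. Let $G\subseteq A_\delta$ be open, and put $H=A_\delta\setminus G$. By the induction hypothesis and Lemma 5.1, it suffices to cover $G{\restriction}\delta$, apart from a thin set, by countably many clopen subsets of $G$.

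Call $U\in\mathcal B$ *fit* if $U\subseteq A_\delta$, the set $(H\cap U){\restriction}\delta$ is thin, and $H\cap U$ is column-small at $\delta$ mod the thin sets.

**Claim 5.3.1.** *Countably many fit sets cover $G{\restriction}\delta$ apart from a thin set.*

*Proof.* Let $(\delta,\beta)\in G$ with $\beta\in E_H$. By Lemma 4.1 a), there is $U\in\mathcal B_\beta$ with $(\delta,\beta)\in U\subseteq A_\delta$ and $H\cap U$ negligible at $(\delta,\beta)$.

For $\alpha\le\delta$ and a column test $Q$ on $\delta$, if $(H\cap U\cap Q){\restriction}\alpha$ belongs to $\mathcal I_\beta$, then it is thin. This follows from (C1) and $\beta\in E_H$. So $U$ is fit, by Lemma 3.1 a).

By Lemma 4.1 b), $\beta\in[\sigma]$ for a pattern $\sigma$ such that $\{\delta\}\times[\sigma]$ lies in a fit set. Apply Lemma 2.2 b) to the family of all such patterns. ⊣

**Claim 5.3.2.** *If $U$ is fit, then some clopen subset of $G$ contains $U{\restriction}\delta$ apart from a thin set.*

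*Proof.* Apply Lemma 3.2 in the column frame, with $I=(0,\delta]$, the ideal of thin sets, and $\mathcal C=\{U\cap Q:Q\text{ a column test on }\delta\}$. Let $W=W_\delta\cap U$. This is a $\tau_0$-open subset of $A_{<\delta}$, and it is column-small at $\delta$. Hence it is negligible at every point of column $\delta$.

The closed set $(H\cap U)\setminus W$ is thin. By Lemma 5.2 it lies in a thin clopen set $P$. By the induction hypothesis and $(\dagger)$, there is a relatively clopen $W'\subseteq A_{<\delta}$ with
$$(H\cap U)\setminus P\subseteq W'\subseteq W.$$
Since $W$ is negligible at all points of column $\delta$, the set $W'$ is clopen in $X$. Now $U\setminus(P\cup W')$ is as required. ⊣

The two claims prove the lemma. ∎

**Corollary 5.4.** *Every null set is covered by countably many tame sets.*

**Proof.** A null set is contained in the union of a thin set and the columns outside some club $E\ni0$. Lemma 5.1 handles the thin set.

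Form $P$ as in Lemma 3.4, in the column frame. It is $\tau_0$-open and negligible at all points of the columns in $E'$, so it is clopen. By Lemma 5.3 it is a disjoint union of tame sets, and hence tame. Countably many such sets cover the columns outside $E'$. ∎

**Lemma 5.5.** *Let $Y$ be open, and let $H\subseteq Y$ be null and relatively closed. Then there are disjoint open sets $W,G\subseteq Y$ such that $H\subseteq W$ and $Y\setminus G$ is null.*

**Proof.** Let $M=\{n:Y\cap L_n\text{ is positive}\}$ and $Y^*=Y\cap\bigcup_{n\in M}L_{\le n}$. Then $Y^*$ is open and $Y\setminus Y^*$ is null. Call $\delta$ *relevant* if $r(\delta)\le n$ for some $n\in M$.

For $n\in M$, the set $L_{\le n}\setminus(Y\setminus H)$ is null. Otherwise, by Corollary 4.5, the closed set $X\setminus(Y\setminus H)$ would contain all of $L_n$ apart from a null set, whereas $(Y\setminus H)\cap L_n$ is positive.

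We can therefore choose a club $E$ with $0\in E\subseteq E_H\cup\{0\}$ such that, for every nonzero $\delta\in E$:

- $H(\delta)$ is nonstationary;
- if $\delta$ is relevant, then $(Y\setminus H)(\delta)$ is stationary.

By Lemma 4.4, $H\cap L_{\le r(\delta)}$ is column-small at $\delta$ mod the thin sets for every relevant $\delta\in E'$.

We apply Lemma 3.3 in the column frame, with the ideal of thin sets, $\eta_0=0$, and
$$\begin{aligned}
\mathcal C_{(\varepsilon,\varepsilon']}&=\{R_{\varepsilon',n}\cap Q:\ n<\omega,\ Q\text{ a column test on }\varepsilon'\},\\
\mathcal U&=\{L_{\le n}\cap Q:\ n<\omega,\ Q\text{ a column test}\}.
\end{aligned}$$

**Claim 5.5.1.** *Condition $(*)$ holds.*

*Proof.* Write $U=L_{\le n}\cap Q\cap Q^+$, where $Q$ is a test on $\varepsilon'$ and $Q^+$ is a test on $[\varepsilon',\omega_1)$. Put $U'=R_{\varepsilon',n}\cap Q$ and $T=T_{\varepsilon',n}$. The required inclusion is immediate.

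Let $\alpha<\varepsilon'$, let $Q'$ be a test on $\varepsilon'$, and suppose that $(H\cap U'\cap Q')(\alpha)$ is stationary. Then $r(\alpha)\le n$, and $S=(H\cap Q\cap Q')(\alpha)$ is stationary. Since $\varepsilon'\in E_H$, (C1) gives $\rho(S)<\varepsilon'$. By (C3) applied to $Q^+$, the set $(H\cap U\cap Q')(\alpha)$ is stationary. Now use Lemma 3.1 a). ⊣

We obtain a $\tau_0$-open set $W_0$ which misses the columns in $E'$ and for which $H\setminus W_0$ is thin. For each relevant $\delta\in E'$, the set $W_0\cap O_\delta\subseteq W_0\cap L_{\le r(\delta)}$ is column-small at $\delta$. So it is negligible at every point of column $\delta$.

By Lemma 5.2, $H\setminus W_0$ lies in a thin, relatively clopen $P\subseteq Y$. For each block $I$, Lemma 5.3 and $(\dagger)$ give a relatively clopen $P_I\subseteq Y\cap p^{-1}I$ with
$$(H\setminus P)\cap p^{-1}I\subseteq P_I\subseteq W_0.$$
Put $W=P\cup\bigcup_IP_I$ and $G=Y^*\setminus W$. Then $W$ is open and null, it contains $H$, and $Y\setminus G$ is null.

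It remains to check that $G$ is open. This is clear at points whose column lies in a block. Any other point of $G$ lies in a relevant column $\delta\in E'$. It belongs to the open set $Y^*\setminus P$, and the set $O_\delta\setminus W_0$ misses every $P_I$. Since $W_0\cap O_\delta$ is $\tau_0$-open and negligible at that point, the condition for openness holds. ∎

## 6. Proofs of the main results

By Lemma 4.2, $X$ is a locally countable, zero-dimensional Hausdorff space of cardinality $\aleph_1$.

**Proposition 6.1.** *$X$ is hereditarily normal.*

**Proof.** It suffices to show that every open subspace $Y$ is normal. Let $H,K$ be disjoint relatively closed subsets of $Y$.

One of them is null. Otherwise, by symmetry, $H\cap L_l$ and $K\cap L_m$ are positive for some $l\le m$. Corollary 4.5 would then give $\overline H\cap K\ne\emptyset$.

Suppose that $H$ is null. By Corollary 5.4, $H$ is covered by countably many clopen subsets of the open set $Y\setminus K$. Take $G$ from Lemma 5.5. Its closure misses $H$. The set $K\setminus G$ is null, so it is covered by countably many clopen subsets of $Y\setminus H$.

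Thus each of $H$ and $K$ is covered by countably many open sets whose closures miss the other. By the usual subtraction argument, they have disjoint open neighborhoods. ∎

**Proof of Theorem 1.1.** Consider the open subspace $L_0$. It is normal by Proposition 6.1. By Corollary 4.5, every relatively closed subset of $L_0$ either is null or has null complement in $L_0$.

Let $V\subseteq L_0$ be open. If $V$ is null, it is a countable union of clopen sets by Corollary 5.4. Otherwise $H=L_0\setminus V$ is null. Lemma 5.5 gives a null open set $W$ with $H\subseteq W\subseteq L_0$, and
$$V=(L_0\setminus W)\cup(V\cap W).$$
The first set on the right is relatively closed, and the second is null and open. So $V$ is an $F_\sigma$ in $L_0$. Hence $L_0$ is perfectly normal, and all its closed sets are zero sets.

The closed subsets of $L_0$ with null complement form an ultrafilter of zero sets. It has the countable intersection property, since the null sets form a $\sigma$-ideal and $L_0$ is positive. It is free, since each point has a countable clopen neighborhood. Therefore $L_0$ is not realcompact. ∎

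**Proof of Theorem 1.2.** It remains to show that $X$ is not countably paracompact. The sets $L_{\le n}$ form an increasing open cover. Suppose that closed sets $F_n\subseteq L_{\le n}$ cover $X$. Then some $F_n$ is positive. By Corollary 4.5 it contains a point of rank $n+1$, a contradiction. ∎

**Proof of Corollary 1.3.** We attach a countable dense set of isolated points, in the manner of Rudin [14]. Let $\mathcal F$ be the set of continuous maps from $X$ to $[0,1]$. By hypothesis $|\mathcal F|\le2^{\aleph_0}$, so the cube $[0,1]^{\mathcal F}$ is separable. Embed $X$ in it canonically, and choose a sequence $(z_n)$ in the cube all of whose tails are dense. Let
$$Y=(X\times\{\omega\})\cup\{(z_n,n):n<\omega\}\subseteq[0,1]^{\mathcal F}\times(\omega+1),$$
and identify $X$ with $X\times\{\omega\}$. The points $(z_n,n)$ are isolated and form a dense set. Since $X$ is closed in $Y$, the space $Y$ is not countably paracompact.

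Let $H,K\subseteq Y$ be disjoint and closed. Choose $f\in\mathcal F$ equal to $0$ on $H\cap X$ and to $1$ on $K\cap X$. The corresponding coordinate extends $f$ to $Y$. Then
$$(\{f<\tfrac12\}\setminus K)\cup(H\setminus X)\quad\text{and}\quad(\{f>\tfrac12\}\setminus H)\cup(K\setminus X)$$
are disjoint open neighborhoods of $H$ and $K$. So $Y$ is normal. ∎

The CH example of [7] is separable. With Corollary 1.3, this shows that $2^{\aleph_1}=\aleph_2$ already yields a separable Dowker space of size $\aleph_1$.

Our construction does not provide countable local bases, and it does not remove the cardinal arithmetic from Corollary 1.3. We leave the following open.

**Problem 6.2.** *Does ZFC yield a first countable space as in Theorem 1.1 or Theorem 1.2?*

**Problem 6.3.** *Is there a separable Dowker space whenever $\aleph_1<2^{\aleph_0}<2^{\aleph_1}$?*
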